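\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath, hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hecke}{{\sf Hecke}}
\newcommand{\wt}{{\sf wt}}
\newcommand{\abs}{{\sf abs}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\GG}{{\mathfrak G}}
\newcommand{\Sch}{{\mathfrak S}}

\begin{document}
\pagestyle{plain}
\title{Hecke word enumeration, Pieri paths, and the Hodge index theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{Hecke word} for a permutation $w$ is a word in the simple transpositions
whose Demazure product is $w$. C.~Monical-B.~Pankow-A.~Yong proposed Monte Carlo
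estimators for the number of such words of a given length, without a bound on the
sample size. We give a \emph{fully polynomial randomized approximation scheme} for
this number, valid for every permutation and every length, together with an almost
uniform sampler. We also approximate the principal specialization of any
\emph{Grothendieck polynomial}. The algorithm is a random walk on sequences of
permutations joined by Pieri's rule and by divided differences. Its spectral gap
comes from the Hodge index theorem, applied to a surface with a hyperplane section
that breaks into exponentially many curves.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

\subsection{Hecke words}
Write $s_i=(i,i+1)\in S_n$, and let $\ell(w)$ be the number of inversions of
$w\in S_n$. Let $u\star s_i$ be whichever of $u$ and $us_i$ is longer. The
\emph{Demazure product} of a word $(i_1,\ldots,i_N)$ is
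$id\star s_{i_1}\star\cdots\star s_{i_N}$, evaluated from the left. We write
$\Hecke(w,N)$ for the set of words of length $N$ with Demazure product $w$.

For $N=\ell(w)$ these are the reduced words of $w$. For larger $N$ they are the
$K$-theoretic counterparts: up to sign, $\#\Hecke(w,N)$ is the coefficient of
$x_1\cdots x_N$ in the stable Grothendieck polynomial of
S.~Fomin-A.~N.~Kirillov \cite{FK}. They also have a probabilistic meaning. Start at
$id$, and $N$ times put a uniformly random pair of adjacent entries in decreasing
order. This is a discrete-time version of the oriented swap process of
O.~Angel-A.~Holroyd-D.~Romik \cite{AHR}, and it ends at $w$ with probability
$\#\Hecke(w,N)/(n-1)^N$.

C.~Monical-B.~Pankow-A.~Yong \cite[Section~5]{MPY} estimate $\#\Hecke(w,N)$ by
importance sampling. Their estimators are unbiased, but they come with no variance
bound. Already for the longest element of $S_{10}$ and $N=46$, the standard errors
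reported after $10^8$ samples are comparable to the answer. \emph{Can
$\#\Hecke(w,N)$ be estimated to small relative error in polynomial time?} Our main
result says that it can.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $w\in S_n$, $N\geq 0$ and
$0<\epsilon<1$, runs in time polynomial in $n$, $N$ and $1/\epsilon$, and returns
a number $\widehat H$ with
\[{\mathbb P}\Big(\big|\widehat H-\#\Hecke(w,N)\big|\leq\epsilon\cdot\#\Hecke(w,N)\Big)\geq \frac34.\]
If $\Hecke(w,N)\neq\emptyset$, one can also sample from it in polynomial time, with
total variation distance at most $\epsilon$ from the uniform distribution.
\end{theorem}

An algorithm with this guarantee is a \emph{fully polynomial randomized
approximation scheme} (FPRAS). As usual, taking a median of independent runs
lowers the failure probability to $\delta$ at a cost of $O(\log(1/\delta))$.

\subsection{Grothendieck polynomials}
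Put $D=\binom n2$. A \emph{pipe dream} is a subset $P$ of the $D$ cells $(i,j)$
with $i,j\geq1$ and $i+j\leq n$. Cell $(i,j)$ carries the letter $s_{i+j-1}$. Read
the rows from top to bottom, each from right to left, and let ${\sf Dem}(P)$ be the
Demazure product of the letters of $P$. The \emph{$\beta$-Grothendieck polynomial}
of \cite{FK} is
\[\GG^\beta_w=\sum_{{\sf Dem}(P)=w}\beta^{\#P-\ell(w)}\prod_{(i,j)\in P}x_i .\]
Let $f_j(w)$ count the pipe dreams with ${\sf Dem}(P)=w$ and $\#P=\ell(w)+j$. Set
\begin{equation}\label{eqn:Z}
Z_w(q)=\GG_w^{\,q-1}(1,\ldots,1)=\sum_{j}f_j(w)(q-1)^j.
\end{equation}
Thus $Z_w(2)$ counts all pipe dreams for $w$, reduced or not. See
\cite{BGGL, MPPY} for recent work on these specializations. We deduce
Theorem~\ref{thm:main} from the following result and its proof.

\begin{theorem}\label{thm:groth}
There is an FPRAS for $Z_w(q)$, for $w\in S_n$ and rational $q\geq0$. Its running
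time is polynomial in $n$, $1+q$, $1/\epsilon$ and the bit-length of $q$.
\end{theorem}

A.~Morales-G.~Panova-L.~Petrov-D.~Yeliussizov \cite{MPPY} study the Demazure product
of a random pipe dream. We can compute its law to small \emph{relative} error, even
at permutations of exponentially small probability.

\begin{corollary}\label{cor:prob}
Let $P$ contain each cell independently with rational probability $0<p<1$. There
is an FPRAS for ${\mathbb P}({\sf Dem}(P)\geq w)$, where $\geq$ is Bruhat order.
There is also one for ${\mathbb P}({\sf Dem}(P)=w)$, whose running time depends
polynomially on $1/(1-p)$ as well.
\end{corollary}

\subsection{Computational complexity and randomization}
S.~Dittmer-I.~Pak \cite{DP} conjectured that counting reduced words exactly is
$\#{\sf P}$-complete, so approximation is the natural goal. When $w$ avoids $321$,
its reduced words are the linear extensions of a poset, and these can be sampled by
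the Markov chain of A.~Karzanov-L.~Khachiyan \cite{KK}.
D.~Anderson-G.~Panova-L.~Petrov \cite{APP} compute $Z_w(1)$ exactly for $n$ up to
about $20$, and experiment with a Markov chain on bumpless pipe dreams. We know of
no earlier approximation scheme for Hecke words of arbitrary length, or for
$Z_w(q)$ with $q\neq1$.

The passage to $K$-theory is not a matter of reweighting uniformly random reduced
objects: Example~\ref{exa:variance} shows that this can take superexponentially
many samples. Our walk does not move on words or pipe dreams at all. In
Section~\ref{sec:2} we write $Z_w(q)$ as a positive sum over \emph{Pieri paths},
which are sequences of permutations governed by the \emph{cohomological} Pieri
rule. In Section~\ref{sec:3} we find the paths among the components of a hyperplane
section of an irreducible surface. The Hodge index theorem then gives a Poincar\'e
inequality on the graph of components. Some components have degree zero and are not
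paths, so a second inequality is needed to bound the time the walk spends on them.
Section~\ref{sec:4} assembles the algorithm.

Two of the ideas involved are due to others. First, K.-H.~Nguyen-Dang-Z.~Wang
\cite{NDW} realize the coefficients of Grothendieck polynomials as intersection
numbers of vector bundles on Bott-Samelson towers. They use this to prove Lorentzian
conjectures of J.~Huh-J.~Matherne-K.~M\'esz\'aros-A.~St.~Dizier \cite{HMMS}; see
also Y.~Cid-Ruiz \cite[Appendix~A]{CR}. Our formula (\ref{eqn:operator}) is a
statement of the same type, and we prove it directly in the form we need. Second,
the principle that a quadratic form with one positive eigenvalue yields a spectral
gap appears in work of I.~Izmestiev \cite{Izm} on polytopes,
N.~Anari-K.~Liu-S.~Oveis Gharan-C.~Vinzant \cite{ALOV} on matroids, and
J.~Leake-K.~Lindberg-S.~Oveis Gharan \cite{LLO} on chains in lattices.

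\section{Pieri paths}\label{sec:2}

From now on $n\geq2$, $w\in S_n$ is fixed, and $\ell=\ell(w)$.

\subsection{Preliminaries}
Let $R$ be a \emph{reduced} pipe dream for $w$, that is, ${\sf Dem}(R)=w$ and
$\#R=\ell$. A cell outside $R$ is \emph{absorbable} if its letter is a right descent
of the product of the letters of $R$ that are read before it. Let $\abs(R)$ be the
set of absorbable cells. The next lemma is standard (cf.~\cite{KM}).

\begin{lemma}\label{lemma:abs}
$Z_w(q)=\sum_R q^{\#\abs(R)}$, and $Z_w(q)\leq(1+q)^D$ for $q\geq0$.
\end{lemma}
\begin{proof}
Delete from a pipe dream the letters that do not change the running Demazure
product. This shows that the pipe dreams for $w$ are, uniquely, the sets $R\cup A$
with $A\subseteq\abs(R)$. The formula follows from (\ref{eqn:Z}).

Now read the cells backwards, keeping track of the product $u$ of the letters of
$R$ not yet passed. Initially $u=w$. A cell lies in $R\cup\abs(R)$ exactly when its
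letter is a right descent of $u$. Hence $\abs(R)$ determines $R$, which gives the
bound.
\end{proof}

\begin{example}\label{exa:variance}
Let $w=2143\cdots 2k\ 2k-1$. Its letters commute, so
$Z_w(q)=\prod_{i=1}^k(1+q+\cdots+q^{2i-2})$. For a uniformly random $R$, the
estimator $2^{\#\abs(R)}$ of $Z_w(2)/Z_w(1)$ has relative second moment
\[\frac{Z_w(4)Z_w(1)}{Z_w(2)^2}\geq\prod_{i=1}^k\frac{2i-1}{3}.\]
This grows faster than any exponential in $k$.\qed
\end{example}

We refer to \cite{Manivel} for Schubert calculus. Let $X$ be the variety of complete
flags $F=(F_1\subset\cdots\subset F_n)$ in ${\mathbb C}^n$, and put
$z_i=-c_1(F_i/F_{i-1})$. Then $H^*(X)$ is ${\mathbb Z}[z_1,\ldots,z_n]$ modulo the
ideal generated by symmetric polynomials without constant term. The Schubert
polynomials $\Sch_y$, for $y\in S_n$, form a basis. The divided difference
$\partial_i$ sends $\Sch_y$ to $\Sch_{ys_i}$ if $\ell(ys_i)<\ell(y)$, and to $0$
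otherwise.

Write $y\lessdot y'$ for a cover in Bruhat order, and $t_{ab}$ for a transposition.
For $0\leq c\leq n$, write $y\xrightarrow{c}y'$ if for some $k\geq0$ there is a chain
\[y\lessdot yt_{a_1b_1}\lessdot\cdots\lessdot yt_{a_1b_1}\cdots t_{a_kb_k}=y',
\qquad a_i\leq c<b_i,\quad b_1,\ldots,b_k\text{ distinct}.\]
The \emph{Pieri rule}, in the form proved by F.~Sottile \cite[Theorem~1]{Sottile},
says that
\[\Sch_y\cdot h_k(z_1,\ldots,z_c)=\sum\Sch_{y'},\]
summed over $y\xrightarrow{c}y'$ with $\ell(y')=\ell(y)+k$. Here $h_k$ is the
complete homogeneous symmetric polynomial. Let $\Pi_c(\theta)$ denote multiplication
by
\[\prod_{i=1}^c(1-\theta z_i)^{-1}=\sum_{k\geq0}\theta^kh_k(z_1,\ldots,z_c).\]

The relation $y\xrightarrow{c}y'$ can be tested in polynomial time. It requires
each nontrivial cycle of $y^{-1}y'$ to contain exactly one index $\leq c$. Each such
cycle has a unique factorization into transpositions $t_{ab}$ with distinct $b$'s.
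Whether a factor raises the length does not depend on how the cycles are
interleaved, so it suffices to test one interleaving.

\subsection{Description of the paths}
For $1\leq r\leq n$ let $c_r=\#\{i<r: w(i)>w(r)\}$, so that $\sum_r c_r=\ell$.
\emph{Block $r$} is the following list of operators, in order of application:
\[\Pi_{c_r}(q),\quad \Pi_{c_r+1}(1),\quad \partial_{c_r+1},\ \partial_{c_r+2},\ \ldots,\ \partial_{r-1}.\]
Concatenate the blocks $n,n-1,\ldots,1$, and call the resulting operators
$O_1,\ldots,O_m$ the \emph{steps}. There are $2n$ \emph{Pieri steps} and $D-\ell$
divided differences, so $m\leq D+2n$. If $O_j$ is a Pieri step we write
$O_j=\Pi_{c(j)}(\theta_j)$, where $\theta_j$ is $q$ or $1$.

A pair $(y,y')$ is \emph{valid} for $\partial_i$ if $y'=ys_i$ and
$\ell(y')<\ell(y)$; its weight is $1$. It is \emph{valid} for $\Pi_c(\theta)$ if
$y\xrightarrow{c}y'$; its weight is $\theta^{\ell(y')-\ell(y)}$.

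A \emph{labelling} is any sequence $\ba=(y_0,\ldots,y_m)$ in $S_n$ with
$y_0=y_m=id$. It is a \emph{Pieri path} if $(y_{j-1},y_j)$ is valid for $O_j$ for
every $j$. The product of the weights of these pairs is a monomial
$\wt(\ba)=q^{\deg\ba}$. Let $\Omega$ be the set of Pieri paths.

\begin{theorem}\label{thm:paths}
$Z_w(q)=\sum_{\ba\in\Omega}q^{\deg\ba}$.
\end{theorem}
\begin{proof}
Every step preserves the ideal defining $H^*(X)$. By the Pieri rule it is therefore
enough to prove, for $q>0$, that
\begin{equation}\label{eqn:operator}
Z_w(q)=\big(O_m\cdots O_2O_1(1)\big)\big|_{z=0}
\end{equation}
in the ring of power series in $z_1,\ldots,z_n$. Put
\[u_i=1-z_i,\qquad v_i=q^{-1}-z_i,\qquad x_i=1/v_i,\qquad\beta=1-q^{-1},\]
and write $\GG_y=\GG_y^\beta(x_1,\ldots,x_n)$. By \cite{FK}, the longest element has
$\GG_{w_0}=\prod_i x_i^{n-i}$. Also, if $y(i)>y(i+1)$ then $\GG_{ys_i}$ is the
divided difference of $(1+\beta x_{i+1})\GG_y$ with respect to $x_i,x_{i+1}$. We
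have $1+\beta x_{i+1}=u_{i+1}/v_{i+1}$ and
$x_i-x_{i+1}=(z_i-z_{i+1})/(v_iv_{i+1})$. So in the variables $z$ the recurrence
reads
\begin{equation}\label{eqn:rec}
\GG_{ys_i}=\partial_i(v_iu_{i+1}\GG_y).
\end{equation}

Let $w^{(r)}$ be $w$ with its first $r$ entries sorted in decreasing order. Set
\[\Psi_r=\frac{\GG_{w^{(r)}}}{U_r}\prod_{i\leq r}v_i^{\,r-i},
\qquad\text{where } U_r=\prod_{r<r'\leq n}u_1u_2\cdots u_{r'}.\]
Then $\Psi_n=1$. Fix $r\geq1$ and write $c=c_r$. We claim that
\begin{equation}\label{eqn:block}
\Psi_{r-1}=\partial_{r-1}\cdots\partial_{c+1}
\left(\frac{\Psi_r}{u_1\cdots u_{c+1}\,v_1\cdots v_c}\right).
\end{equation}
For $c\leq i\leq r-1$ define
\[g_i=\frac{u_{i+2}\cdots u_r}{v_1\cdots v_i}\prod_{k\leq r}v_k^{\,r-k}.\]
The expression in parentheses in (\ref{eqn:block}) equals
$g_c\GG_{w^{(r)}}/U_{r-1}$, and $U_{r-1}$ is symmetric in $z_1,\ldots,z_r$. For
$c<i\leq r-1$ we have $g_{i-1}=v_iu_{i+1}g_i$, and $g_i$ is symmetric in
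$z_i,z_{i+1}$. Hence (\ref{eqn:rec}) gives
$\partial_i(g_{i-1}\GG_y)=g_i\GG_{ys_i}$ whenever $y(i)>y(i+1)$.

In $w^{(r)}$ the value $w(r)$ is in position $c+1$. The transpositions
$s_{c+1},\ldots,s_{r-1}$ move it past smaller values to position $r$, and the result
is $w^{(r-1)}$. Since $g_{r-1}=\prod_{k\leq r-1}v_k^{\,r-1-k}$, this proves
(\ref{eqn:block}).

The right side of (\ref{eqn:block}) is $q^{c_r}$ times the result of applying block
$r$ to $\Psi_r$. Thus $\Psi_0=q^{\ell}O_m\cdots O_1(1)$. At $z=0$ we have
$\Psi_0=\GG_w^\beta(q,\ldots,q)=q^\ell Z_w(q)$, because $\beta q=q-1$. This is
(\ref{eqn:operator}).
\end{proof}

One path is easy to write down. In block $r$, stay at $id$ during $\Pi_{c_r}(q)$,
move to $s_{r-1}\cdots s_{c_r+1}$ during $\Pi_{c_r+1}(1)$, and return to $id$ by the
divided differences. Call this path $\ba_0$. It has degree $0$, so
\begin{equation}\label{eqn:bounds}
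1\leq Z_w(q)\leq(1+q)^D,\qquad\text{and}\qquad 0\leq\deg\ba\leq D\ \text{ for all }\ba\in\Omega.
\end{equation}

\subsection{Links}
Suppose two labellings agree except in one position $j$, where they have labels
$y\lessdot y'$. They are joined by a \emph{link} if $O_1,\ldots,O_j$ are valid in
the labelling that uses $y$, and $O_{j+1},\ldots,O_m$ are valid in the labelling
that uses $y'$. The weight $\wt(\lambda)$ of this link $\lambda$ is the product of
the weights of those $m$ valid pairs. In other words, a link is a Pieri path with
one extra upward Bruhat cover inserted between two steps.

The links form a graph on the labellings. Each labelling lies on at most
$\Delta:=mD$ links, and these can be listed in polynomial time.

\begin{example}
Let $w=132$. The steps are
\[\Pi_1(q),\ \Pi_2(1),\ \partial_2,\ \Pi_0(q),\ \Pi_1(1),\ \partial_1,\ \Pi_0(q),\ \Pi_1(1).\]
There are two Pieri paths, in agreement with $Z_w(q)=1+q$. In the table below
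$y_5=213$ and $y_6=y_7=y_8=123$ throughout. Consecutive rows are joined by links of
weight $1$.
\[\begin{array}{cccc|l}
y_1&y_2&y_3&y_4&\\ \hline
123&132&123&123&\text{the path $\ba_0$, of weight $1$}\\
123&132&123&213&\text{$O_4$ is not valid}\\
123&132&213&213&\text{$O_3$ is not valid}\\
123&231&213&213&\text{$O_2$ is not valid}\\
213&231&213&213&\text{the path of weight $q$}
\end{array}\]
So a walk along links has to pass through labellings that are not paths.\qed
\end{example}

The algorithm rests on two inequalities. Put
\[d=\binom{n+1}{2}+\ell\qquad\text{and}\qquad M=2dmn\max(1,q).\]

\begin{theorem}\label{thm:two}
Let $q>0$.
\begin{itemize}
\item[(I)] The total weight of all links is at most $\Delta\cdot Z_w(q)$.
\item[(II)] For every real function $\psi$ on labellings,
\[\min_{\xi\in{\mathbb R}}\sum_{\ba\in\Omega}\wt(\ba)\big(\psi(\ba)-\xi\big)^2
\leq 2M\sum_{\text{\rm links }\lambda=\{\ba,\bb\}}\wt(\lambda)\big(\psi(\ba)-\psi(\bb)\big)^2.\]
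\end{itemize}
\end{theorem}

\section{Proof of Theorem~\ref{thm:two}}\label{sec:3}

\subsection{A Bott-Samelson variety}
Let $E$ be the standard flag. Let ${\mathcal B}$ consist of the sequences of flags
$(F^0,\ldots,F^m)$ with $F^m=E$ such that
\begin{itemize}
\item $F^{j-1}=F^j$ if $O_j$ is a Pieri step, and
\item $F^{j-1}_k=F^j_k$ for all $k\neq i$ if $O_j=\partial_i$.
\end{itemize}
This is a tower of ${\mathbb P}^1$-bundles of dimension $D-\ell$. Pushing forward
along a ${\mathbb P}^1$-bundle of the tower is the corresponding divided difference.
Thus (\ref{eqn:operator}) says that
\begin{equation}\label{eqn:BS}
Z_w(q)=\int_{\mathcal B}\ \prod_{j\text{ Pieri}}\ \sum_{k\geq0}\theta_j^k\,{\sf s}_k\big(F^j_{c(j)}\big),
\end{equation}
where ${\sf s}_k(F_c)=h_k(z_1,\ldots,z_c)$ is the Segre class. Inserting
multiplication by a class $\omega\in H^*(X)$ after the step $O_j$ multiplies the
integrand by the pullback of $\omega$ along $F^j$.

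\medskip\noindent\emph{Proof of Theorem~\ref{thm:two}(I):}
Let $\omega_k=z_1+\cdots+z_k=-c_1(F_k)$. By Monk's rule, every cover $y'$ of $y$
occurs in $(\omega_1+\cdots+\omega_{n-1})\Sch_y$ with coefficient at least $1$. So
the total weight of the links in position $j$ is at most
$J_{j,1}+\cdots+J_{j,n-1}$, where $J_{j,k}$ is the integral (\ref{eqn:BS}) with the
extra factor $\omega_k(F^j)$. As $1+\cdots+(n-1)=D$, it suffices to show that
$J_{j,k}\leq kZ_w(q)$.

Let ${\mathcal P}$ be the fibre product over ${\mathcal B}$ of the bundles of lines
${\mathbb P}(F^i_{c(i)})$, taken over the Pieri steps $O_i$ with $c(i)\geq1$. It is
irreducible. The hyperplane class $\zeta_i$ of the $i$-th line is pulled back from
${\mathbb P}^{n-1}$, so it is nef. We have
\begin{equation}\label{eqn:P}
Z_w(q)=\sum_{(k_i)\geq0}\ \prod_i\theta_i^{k_i}\int_{\mathcal P}\prod_i\zeta_i^{\,c(i)-1+k_i},
\end{equation}
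and every term is nonnegative. Let $L_r$ be the line attached to the step
$\Pi_{c_r+1}(1)$ of block $r$.

\begin{claim}\label{claim:span}
For each $j$ and $k$, either $F^j_k$ is constant on ${\mathcal P}$, or there are $k$
of the lines $L_1,\ldots,L_n$ that span $F^j_k$ on a dense open subset of
${\mathcal P}$.
\end{claim}
\noindent\emph{Proof of Claim~\ref{claim:span}:}
We go through the blocks in the order $r=1,2,\ldots,n$, that is, starting from
$F^m=E$. Let $F$ be the flag at the end of block $r$ and $F'$ the flag at its
beginning, and put $c=c_r$. The blocks $1,\ldots,r-1$ only move subspaces of
dimension at most $r-2$, so $F_k=E_k$ for $k\geq r-1$. By induction, each $F_k$ with
$k\leq r-1$ is generically spanned by $k$ of $L_1,\ldots,L_{r-1}$.

Now $F'_k=F_k$ for $k\leq c$ and for $k\geq r$, while
\[F_{k-1}+L_r\subseteq F'_k\qquad\text{for }c<k\leq r.\]
Any line of $E_r$ can occur as $L_r$, so generically $L_r\not\subseteq E_{r-1}$. In
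that case the displayed containments are equalities. Finally, each subspace of each
flag inside block $r$ belongs to $F$ or to $F'$.\qed

\medskip
If $F^j_k$ is constant then $J_{j,k}=0$. Otherwise, let $i_1,\ldots,i_k$ be the
steps that carry the spanning lines. The wedge product is a nonzero map from the
tensor product of these lines to $\det F^j_k$. Therefore
$\zeta_{i_1}+\cdots+\zeta_{i_k}-\omega_k(F^j)$ is effective, and it has nonnegative
degree against any product of nef classes. So $J_{j,k}$ is at most the sum of the
$k$ expressions obtained by inserting one $\zeta_{i_p}$ into the integrals in
(\ref{eqn:P}). Since $\theta_{i_p}=1$, each of these is the part of (\ref{eqn:P})
with $k_{i_p}\geq1$. Hence $J_{j,k}\leq kZ_w(q)$.\qed

\medskip
We need one more consequence of (\ref{eqn:BS}). It can also be deduced from the
Lorentzian property proved in \cite{NDW}.

\begin{lemma}\label{lemma:logconcave}
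The sequence $f_0(w),f_1(w),\ldots$ is log-concave and has no internal zeros.
\end{lemma}
\begin{proof}
Assume $w\neq id$. Let ${\mathcal E}'$ be the direct sum of the bundles
$F^j_{c(j)}$ over the steps $\Pi_{c_r}(q)$, and let ${\mathcal E}''$ be the same sum
over the steps $\Pi_{c_r+1}(1)$. Both are subbundles of trivial bundles. By
(\ref{eqn:BS}), the coefficients of $Z_w(q)$ are consecutive mixed degrees of the two
hyperplane classes on the irreducible variety
${\mathbb P}({\mathcal E}')\times_{\mathcal B}{\mathbb P}({\mathcal E}'')$. Such
degrees are log-concave with no internal zeros, by the Khovanskii-Teissier
inequality \cite[Theorem~21]{Huh}. This property passes from the coefficients of
$Z_w(q)$ to those of $Z_w(1+\beta)$ \cite[Corollary~8.4]{Brenti}.
\end{proof}

\subsection{A degeneration}
Let $B$ and $B^-$ be the upper and lower triangular subgroups of $GL_n$. Write $X_y$
and $X^y$ for the closures of the cells $ByE$ and $B^-yE$. These Schubert varieties
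are normal. The class of $X^y$ is $\Sch_y$, and the classes of the $X_y$ form the
dual basis. Let $\gamma(t)={\rm diag}(t^{n-1},\ldots,t,1)$, and let
\[{\mathcal X}=\overline{\{(F,\gamma(t)F,t):t\neq0\}}\subset X\times X\times{\mathbb A}^1.\]
We use the following known fact; see M.~Brion \cite[Section~3.1]{Brion}.

\smallskip
\emph{The scheme-theoretic fibre ${\mathcal X}_0$ is the reduced union
$\bigcup_{y\in S_n}X_y\times X^y$.}
\smallskip

\noindent
Hence ${\mathcal X}_0$ is the union of the orbits $ByE\times B^-y'E$ with $y\leq y'$.
Such an orbit has codimension $\ell(y')-\ell(y)$ in ${\mathcal X}_0$, and it lies on
exactly those components that are indexed by the interval $[y,y']$.

To each step we attach a smooth variety:
\[K_j=\begin{cases}
\{(F^-_j,F^+_j): F^-_j\text{ and }F^+_j\text{ agree outside dimension }i\}&\text{if }O_j=\partial_i,\\
\{(F^-_j,F^+_j,\eta_j): F^-_j=F^+_j,\ \eta_j\in (F^+_j)_{c}\}&\text{if }O_j=\Pi_c(\theta).
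\end{cases}\]
Let ${\mathcal Y}\subset K_1\times\cdots\times K_m\times{\mathbb A}^1$ be the
subscheme defined by
\begin{equation}\label{eqn:Y}
(F_j^+,F_{j+1}^-,t)\in{\mathcal X}\quad(1\leq j<m),\qquad F_m^+=E.
\end{equation}
The fibre ${\mathcal Y}_1$ is a vector bundle over ${\mathcal B}$. It is irreducible
of dimension $(D-\ell)+(2\ell+n)=d$. The vectors $\eta_j$ define a proper map $\eta$
from each fibre to $V=({\mathbb C}^n)^{2n}$. We index the coordinates of $V$ by the
set $A$ of pairs $\alpha=(j,i)$, where $O_j$ is a Pieri step and $1\leq i\leq n$.

Choose $y_j\leq y_j'$ for $1\leq j<m$, and put $y_0'=y_m=id$. The associated
\emph{stratum} of ${\mathcal Y}_0$ is the locus where
$(F_j^+,F^-_{j+1})\in By_jE\times B^-y_j'E$ for all $j<m$. Its \emph{defect} is
$e=\sum_j(\ell(y_j')-\ell(y_j))$. Replacing cells by their closures gives the
\emph{closed stratum}
\begin{equation}\label{eqn:product}
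W=\prod_{j=1}^m\big\{\text{points of }K_j\text{ with }F_j^-\in X^{y'_{j-1}},\ F_j^+\in X_{y_j}\big\}.
\end{equation}
Strata of defect $0$ correspond to labellings. A stratum of defect $1$ lies in
exactly two closed strata of defect $0$, whose labellings differ by one cover.

\begin{claim}\label{claim:transverse}
The map $K_j\to X\times X$ is transverse to every orbit of $B^-\times B$.
Consequently a stratum of defect $e$ is empty or smooth of pure dimension $d-e$, and
it is dense in its closed stratum.
\end{claim}
\noindent\emph{Proof of Claim~\ref{claim:transverse}:}
The map is equivariant for the diagonal action of $GL_n$. The diagonal copy of
$\mathfrak{gl}_n$ together with ${\mathfrak b}^-\oplus{\mathfrak b}$ spans
$\mathfrak{gl}_n\oplus\mathfrak{gl}_n$, and the latter surjects onto every tangent
space of $X\times X$. This is transversality. Every component of a closed stratum
has dimension at least $d-e$, so none lies in the boundary.\qed

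\begin{claim}\label{claim:push}
Let $W$ be a nonempty closed stratum as in (\ref{eqn:product}). If some pair
$(y'_{j-1},y_j)$ is not valid for $O_j$, then $\dim\eta(W)<\dim W$. If all pairs are
valid, then $W$ is nonempty and $\eta_*[W]=[{\mathbb C}^I]$ for a coordinate subspace
${\mathbb C}^I\subseteq V$. The set $I\subseteq A$ contains exactly
$c(j)+\ell(y_j)-\ell(y'_{j-1})$ coordinates of each Pieri step $O_j$.
\end{claim}
\noindent\emph{Proof of Claim~\ref{claim:push}:}
We push forward each factor of (\ref{eqn:product}) separately. By
Claim~\ref{claim:transverse} the factors are generically reduced of the expected
dimension. Write $(y,y')$ for $(y'_{j-1},y_j)$.

If $O_j=\partial_i$, the factor maps to a point. Its pushforward is the coefficient
of $\Sch_{y'}$ in $\partial_i\Sch_y$, which is $1$ for a valid pair and $0$
otherwise.

If $O_j=\Pi_c(\theta)$, the factor is the total space of $F_c$ over the Richardson
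variety $X^y\cap X_{y'}$, whose dimension is $k=\ell(y')-\ell(y)$. Its pushforward to
${\mathbb C}^n$ is an effective cycle of dimension $c+k$, stable under the diagonal
torus. So it is a sum of coordinate subspaces. The number of terms is the Segre
number $\int_{X^y\cap X_{y'}}h_k(z_1,\ldots,z_c)$. By the Pieri rule this is $1$ for
a valid pair and $0$ otherwise.\qed

\medskip
Thus the closed strata of defect $0$ with nonzero pushforward are the Pieri paths,
and those of defect $1$ are the links. Write $I(\ba)$ and $I(\lambda)$ for their
coordinate sets. They have $d$ and $d-1$ elements, respectively.

\subsection{A surface}
Give the coordinate $\alpha=(j,i)$ the positive degree
\[\mu_\alpha=\lceil M/\theta_j\rceil+j(n-i).\]
Let $\tau\in{\mathbb C}^*$ act by sending $t$ to $\tau t$, by applying
$\gamma(\tau)^j$ to $F_j^{\pm}$, and by multiplying the coordinate $\eta_\alpha$ by
$\tau^{\mu_\alpha}$. This action preserves each $K_j$, the conditions (\ref{eqn:Y}),
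and the strata.

Put $\nu=\#A-d+2$. Let $p=(p_0,\ldots,p_\nu)$ be coordinates on
${\mathbb A}^{\nu+1}$, and choose general forms $\varphi_\alpha(p)$ of degrees
$\mu_\alpha$. Define
\[S=\big\{(p,\upsilon)\in({\mathbb A}^{\nu+1}\setminus0)\times{\mathcal Y}\ :\
t(\upsilon)=p_0,\ \ \eta_\alpha(\upsilon)=\varphi_\alpha(p)\text{ for all }\alpha\big\}\big/{\mathbb C}^*.\]
The action is free. Since $t$ and $\eta$ are functions of $p$, the scheme $S$ is
closed in a fibre product of flag bundles over ${\mathbb P}^\nu$. In particular it
is projective. Let $h$ be the pullback of the hyperplane class of
${\mathbb P}^\nu$. For a labelling $\ba$, let $C_\ba\subset S$ be the reduced locus
lying over the closed stratum of $\ba$.

We intersect Weil divisors on a normal projective surface using D.~Mumford's
rational pairing \cite{Mumford}, \cite[Example~8.3.11]{Fulton}. It is defined by
pulling back to a resolution, so it satisfies the Hodge index theorem. For curves
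with no common component it is a sum of nonnegative local terms. These are additive,
and they are the usual ones when one of the divisors is locally principal.

\begin{proposition}\label{prop:surface}
The scheme $S$ is an irreducible surface, and $h^2>0$. Each nonempty $C_\ba$ is a
curve along which $S$ is generically smooth. On the normalization of $S$:
\begin{itemize}
\item[(a)] the divisor of $p_0$ is $\sum_\ba C_\ba$;
\item[(b)] $h\cdot C_\ba=\prod_{\alpha\notin I(\ba)}\mu_\alpha$ if $\ba\in\Omega$,
and $h\cdot C_\ba=0$ otherwise;
\item[(c)] for $\ba\neq\bb$ we have
$C_\ba\cdot C_\bb\leq\prod_{\alpha\notin I(\lambda)}\mu_\alpha$ if $\ba$ and $\bb$
are joined by a link $\lambda$, and $C_\ba\cdot C_\bb=0$ otherwise.
\end{itemize}
\end{proposition}
\begin{proof}
At any $p\neq0$, evaluation is a linear surjection from the space of all tuples
$(\varphi_\alpha)$ onto $V$. We use this, with generic smoothness, in two ways.

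First, for general forms the equations $\eta=\varphi(p)$ are transverse along every
stratum. So the part of $S$ over a stratum of defect $e$ is empty or smooth of
dimension $1-e$. In particular it is empty for $e\geq2$. We call the finitely many
points over strata of defect $1$ the \emph{nodes}.

Second, consider a closed ${\mathbb C}^*$-stable subset of $V$ of dimension less
than $d-e$. Its preimage under $\varphi$ in the hyperplane $p_0=0$ of
${\mathbb P}^\nu$ has dimension less than $1-e$. So for $e\leq1$,
Claim~\ref{claim:push} shows that the part of $S$ over a closed stratum $W$ pushes
forward to $0$ in ${\mathbb P}^\nu$, unless $\eta_*[W]=[{\mathbb C}^I]$. In that case
it pushes forward to the complete intersection
\[\{p_0=0,\ \varphi_\alpha=0\text{ for }\alpha\notin I\},\]
which has degree $\prod_{\alpha\notin I}\mu_\alpha$. For $e=0$ this gives (b). For
$e=1$ it shows that nodes occur only over links, and that there are
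$\prod_{\alpha\notin I(\lambda)}\mu_\alpha$ nodes over $\lambda$.

\smallskip\noindent\emph{Dimension and (a).}
Each of the $m$ conditions in (\ref{eqn:Y}) is the preimage of a subvariety of
codimension $D$ in a smooth variety. Hence every component of $S$ has dimension at
least $d+\nu-\#A=2$. The locus $p_0=0$ has dimension $1$, so it contains no
component. Near a point over a stratum of defect $0$, each copy of the reduced scheme
${\mathcal X}_0$ coincides with its open orbit. By transversality the \emph{scheme}
$\{p_0=0\}$ is a smooth curve there. It follows that $S$ is a smooth surface at that
point and that $p_0$ vanishes to order one. This proves (a).

\smallskip\noindent\emph{Irreducibility.}
By (b), the curve $C_{\ba_0}$ has a one-dimensional image in the hyperplane $p_0=0$.
No component of $S$ lies over that hyperplane, so the image of $S$ in
${\mathbb P}^\nu$ has dimension at least $2$.

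The dense open set $\{p_0\neq0\}$ of $S$ is cut out of the irreducible variety
${\mathbb A}^\nu\times{\mathcal Y}_1$ by the equations
$\eta_\alpha=\varphi_\alpha(1,p_1,\ldots,p_\nu)$. Impose them one at a time. Each is
a general member of the linear system spanned by $\eta_\alpha$ and the monomials in
$p_1,\ldots,p_\nu$ of degree at most $\mu_\alpha$. This system has no base points.
Its image has dimension at least $2$ at every stage, because the projection to
${\mathbb A}^\nu$ does. Bertini's theorem \cite[Th\'eor\`eme~6.3]{Jouanolou} now
shows that $\{p_0\neq0\}$ is smooth and irreducible. So $S$ is an irreducible
surface with two-dimensional image, and $h^2>0$.

\smallskip\noindent\emph{Proof of (c).}
Distinct curves $C_\ba$ and $C_\bb$ can meet only at nodes over a link joining $\ba$
to $\bb$. It remains to show that each node contributes at most $1$. Suppose that in
position $j$ the labels of $\ba$ and $\bb$ are $y\lessdot y'$, respectively. Work
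near the node in a chart where some $p_i=1$.

Since $X_{y'}$ is normal, it is smooth along the cell $ByE$, and $X_y$ is a smooth
divisor in it there. Choose a local function $\rho$ of the flag $F_j^+$ that
vanishes on $X_y$ and cuts it out of $X_{y'}$ to order one. Then $\rho$ vanishes
identically on $C_\ba$. Our equations are transverse to the stratum of the node, so
they are also transverse to the smooth variety $X_{y'}\times X^{y'}$ that contains
its orbit. Thus $C_\bb$ is smooth at the node, and $\rho$ is a local parameter on it.

The strict transform of $C_\bb$ in the normalization is finite and birational over
$C_\bb$. So it has exactly one point over the node, and $\rho$ is a local parameter
there too. Near that point ${\rm div}(\rho)-C_\ba$ is effective and has no component
in common with $C_\bb$. Hence the local term of $C_\ba\cdot C_\bb$ is at most that of
${\rm div}(\rho)\cdot C_\bb$, which is $1$.
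\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:two}(II):}
Subtract a constant from $\psi$ so that the divisor
$\Theta=\sum_\ba\psi(\ba)C_\ba$ has $\Theta\cdot h=0$. The Hodge index theorem gives
$\Theta^2\leq0$. By (a), $C_\ba^2=h\cdot C_\ba-\sum_{\bb\neq\ba}C_\ba\cdot C_\bb$.
Therefore
\begin{equation}\label{eqn:hodge}
\sum_\ba(h\cdot C_\ba)\,\psi(\ba)^2\leq
\sum_{\{\ba,\bb\}}(C_\ba\cdot C_\bb)\big(\psi(\ba)-\psi(\bb)\big)^2.
\end{equation}
(This is the classical computation showing that a hyperplane section is connected.)

For $\alpha=(j,i)$, the choice of $M$ gives
\[\frac{M}{\theta_j}\leq\mu_\alpha\leq\frac{M}{\theta_j}+mn\leq\Big(1+\frac1{2d}\Big)\frac{M}{\theta_j}.\]
Put $\Gamma=\prod_{\alpha\in A}\mu_\alpha\cdot\prod_j\theta_j^{c(j)}$. By (b), (c)
and the count of coordinates in Claim~\ref{claim:push}, every path $\ba$ and every
link $\lambda=\{\ba',\bb'\}$ satisfy
\[h\cdot C_\ba\geq\tfrac12\,\Gamma M^{-d}\,\wt(\ba),\qquad
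C_{\ba'}\cdot C_{\bb'}\leq\Gamma M^{-(d-1)}\,\wt(\lambda).\]
Here we used $(1+\frac1{2d})^d<2$. Substituting into (\ref{eqn:hodge}) proves
(II).\qed

\section{The approximation algorithms}\label{sec:4}

\subsection{A random walk}
Fix $q>0$ and let $\pi_q(\ba)=\wt(\ba)/Z_w(q)$ for $\ba\in\Omega$. Apply
Theorem~\ref{thm:two}(II) to the indicator function of a connected component of the
graph of links. It shows that all paths lie in one component, and we restrict to that
component. Put $\Lambda=2\Delta/\min(1,q)$ and
\[\kappa(\ba)=\begin{cases}\Lambda\cdot\wt(\ba)&\text{if }\ba\in\Omega,\\
\sum_{\lambda\ni\ba}\wt(\lambda)&\text{otherwise.}\end{cases}\]
A \emph{move} from $\ba$ crosses each link $\lambda\ni\ba$ with probability
$\wt(\lambda)/\kappa(\ba)$, and stays at $\ba$ with the remaining probability.

A link on a path $\ba$ is obtained by shortening one Pieri step of $\ba$ by one. So
its weight is $\wt(\ba)$ or $\wt(\ba)/q$. Hence moves are well defined, and a move
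from a path stays put with probability at least $\frac12$. The resulting chain is
irreducible and is reversible with respect to $\kappa$.

A \emph{round} starts at a path and consists of one or more moves, ending as soon as
the walk is again in $\Omega$. Rounds form a Markov chain on $\Omega$ that is
reversible with respect to $\pi_q$.

\begin{proposition}\label{prop:gap}
The chain of rounds has nonnegative eigenvalues, and its spectral gap is at least
\[\frac1{2M\Lambda}\geq\frac{\min(q,1/q)}{O(n^9)}.\]
A round started from $\pi_q$ consists of at most $2$ moves on average.
\end{proposition}
\begin{proof}
The eigenvalues are nonnegative because the holding probabilities are at least
$\frac12$. Let $P$ and $P_\Omega$ be the transition operators for moves and for
rounds. Given $\psi:\Omega\to{\mathbb R}$, extend it by letting $\psi(\ba)$ be the
expected value of $\psi$ at the first path reached from $\ba$. Then $P\psi=\psi$ off
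$\Omega$, and $P\psi=P_\Omega\psi$ on $\Omega$. So
\[\Lambda Z_w(q)\,\langle\psi,(1-P_\Omega)\psi\rangle_{\pi_q}
=\sum_\ba\kappa(\ba)\,\psi(\ba)\,\big((1-P)\psi\big)(\ba)
=\sum_{\lambda=\{\ba,\bb\}}\wt(\lambda)\big(\psi(\ba)-\psi(\bb)\big)^2.\]
By Theorem~\ref{thm:two}(II), the right side is at least
$Z_w(q){\sf Var}_{\pi_q}(\psi)/2M$. This bounds the gap.

By Kac's formula, the mean length of a round is the total mass of $\kappa$ divided by
$\kappa(\Omega)=\Lambda Z_w(q)$. By Theorem~\ref{thm:two}(I), the mass outside
$\Omega$ is at most $2\Delta Z_w(q)\leq\Lambda Z_w(q)$.
\end{proof}

\subsection{Estimating $Z_w(q)$}
Proposition~\ref{prop:gap} bounds the length of a round only on average. We therefore
raise $q$ slowly, so that the walk is always close to equilibrium. The same schedule
gives the usual product estimator (cf.~\cite{JS}).

Let $q_0=\epsilon/(8D)$. By (\ref{eqn:bounds}) we have
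$1\leq Z_w(q)\leq e^{\epsilon/8}$ for $q\leq q_0$, and in that case we return $1$.
Otherwise define $q_{i+1}=\min\{q,(1+1/D)q_i\}$, and let $L$ be the first index with
$q_L=q$. Then $L=O(1+D\log(q/q_0))$. One \emph{run} is the following procedure, in
which $T$ is specified below.

\hrulefill

\indent $\ba=\ba_0$\\
\indent for $i=0,1,\ldots,L$\\
\indent\indent\indent starting at $\ba$, perform $T$ rounds with parameter $q_i$\\
\indent\indent\indent let $\ba$ be the path reached\\
\indent\indent\indent if $i<L$ then ${\sf X}_i=(q_{i+1}/q_i)^{\deg\ba}$\\
\indent return $\ba$ and ${\sf X}_0,\ldots,{\sf X}_{L-1}$

\hrulefill

\begin{proposition}\label{prop:run}
Let $0<\delta<1$. There is a choice of $T$ for which the law of $\ba$ at the end of
phase $i$ lies between $(1-\delta)\pi_{q_i}$ and $(1+\delta)\pi_{q_i}$ for every $i$,
and for which the expected time of a run is polynomial in $n$, $1+q$, $1/\epsilon$,
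$\log(1/\delta)$ and the bit-length of the input.
\end{proposition}
\begin{proof}
For a reversible chain with nonnegative eigenvalues, gap $g$ and stationary law
$\pi$, the $T$-step probabilities from any state equal $\pi$ up to relative error
$e^{-gT}/\min\pi$ \cite[Section~12.2]{LP}. By (\ref{eqn:bounds}),
\[\min\pi_{q_i}\geq\big(\min(1,q_i)/(1+q_i)\big)^D.\]
Since $q_0\leq q_i\leq q$, Proposition~\ref{prop:gap} gives a polynomial $T$ with the
first property.

We have $\pi_{q_0}(\ba_0)=1/Z_w(q_0)\geq\frac12$. Also
$\pi_{q_{i-1}}\leq(1+1/D)^D\pi_{q_i}\leq3\pi_{q_i}$ for $i\geq1$. So phase $i$ starts
from a law that is at most $6\pi_{q_i}$, and rounds preserve this bound. By
Proposition~\ref{prop:gap}, the phase uses at most $12T$ moves on average. A move has
polynomially many options, with rational probabilities of polynomial bit-length. So
it takes expected polynomial time.
\end{proof}

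\noindent\emph{Proof of Theorem~\ref{thm:groth}:}
Each ${\sf X}_i$ lies in $[1,3]$. Under $\pi_{q_i}$ its mean is
$Z_w(q_{i+1})/Z_w(q_i)$, by Theorem~\ref{thm:paths}. Take $\delta=\epsilon/(16L)$,
and average each ${\sf X}_i$ over $O(L^2\epsilon^{-2}\log(2L))$ independent runs. By
Hoeffding's inequality, with probability at least $0.9$ every average is within a
factor $1\pm\epsilon/(8L)$ of the corresponding ratio. Their product then estimates
$Z_w(q)/Z_w(q_0)$ within a factor $e^{\pm\epsilon/4}$. So it estimates $Z_w(q)$
within a factor $1\pm\epsilon$.

Abort if the running time exceeds ten times the bound on its expectation. By Markov's
inequality this adds at most $0.1$ to the probability of failure.\qed

\medskip\noindent\emph{Proof of Corollary~\ref{cor:prob}:}
It suffices to check that
\[{\mathbb P}({\sf Dem}(P)=w)=p^\ell(1-p)^{D-\ell}Z_w\Big(\frac1{1-p}\Big),\qquad
{\mathbb P}({\sf Dem}(P)\geq w)=p^\ell Z_w(1-p).\]
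The first identity is immediate from (\ref{eqn:Z}). For the second, read $P$
backwards, starting with $u=w$. Whenever the current letter $s$ of $P$ is a right
descent of $u$, select it and replace $u$ by $us$. By the lifting property of Bruhat
order, this ends at $id$ exactly when ${\sf Dem}(P)\geq w$. It selects a given reduced
pipe dream $R$ for $w$ exactly when $R\subseteq P$ and $P\cap\abs(R)=\emptyset$. Now
apply Lemma~\ref{lemma:abs}.\qed

\subsection{Estimating $\#\Hecke(w,N)$}
We first stabilize, and then extract a single coefficient.

\medskip\noindent\emph{Proof of Theorem~\ref{thm:main}:}
The cases $w=id$ and $N<\ell$ are trivial, so exclude them. Put $j=N-\ell$ and
\[k=N+\lceil10(n+N)^2/\epsilon\rceil.\]
Let $v=1^k\times w\in S_{k+n}$. It fixes $1,\ldots,k$ and sends $k+i$ to $k+w(i)$.
Write $f_i=f_i(v)$ and $D'=\binom{k+n}2$.

A pipe dream for $v$ with $N$ cells amounts to a word in $\Hecke(w,N)$, with its
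letters shifted by $k$, and a suitable weakly increasing assignment of rows to the
letters. Every strictly increasing assignment with values in $\{1,\ldots,k\}$ is
suitable. Hence
\begin{equation}\label{eqn:sandwich}
\binom kN\leq\frac{f_j}{\#\Hecke(w,N)}\leq\binom{k+n+N}{N}\leq e^{\epsilon/10}\binom kN.
\end{equation}
So it is enough to estimate $f_j$.

Repeating the last letter shows that $\#\Hecke(w,N+1)\geq\#\Hecke(w,N)$. The lower
bound in (\ref{eqn:sandwich}) also holds with $N+1$ and $j+1$. Therefore
\[\frac{f_{j+1}}{f_j}\geq e^{-\epsilon/10}\,\frac{k-N}{N+1}\geq1.\]
On the other hand $f_i=\sum_{\ba}\binom{\deg\ba}{i}$, summed over the Pieri paths of
$v$. Hence $f_{j+1}\leq D'f_j$. Thus $\beta^*=f_j/f_{j+1}$ lies in $[1/D',1]$. By
Lemma~\ref{lemma:logconcave}, the sequence $f_i(\beta^*)^i$ is largest at $i=j$.

For $0<\beta\leq1$, draw a Pieri path $\ba$ of $v$ from $\pi_{1+\beta}$. Then draw a
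binomial random variable ${\sf J}$ with $\deg\ba$ trials and success probability
$\beta/(1+\beta)$. We have
\begin{equation}\label{eqn:thin}
p(\beta):={\mathbb P}({\sf J}=j)=\frac{f_j\,\beta^j}{Z_v(1+\beta)}.
\end{equation}
Consider the grid of values $\beta=(1+1/D')^{-i}$, for
$0\leq i\leq\lceil2D'\log D'\rceil$. One of them is within a factor $1+1/D'$ of
$\beta^*$. For that value, none of the at most $D'+1$ nonzero terms $f_i\beta^i$
exceeds $3f_j\beta^j$. So $p(\beta)\geq1/(6D')$.

Use Proposition~\ref{prop:run} to estimate $p(\beta)$ at every grid point, with
additive error at most $\epsilon/(100D')$. Choose the $\beta$ with the largest
estimate. That estimate is at least $1/(7D')$, so it is accurate to a factor
$1\pm\epsilon/10$. Next estimate $Z_v(1+\beta)$ to a factor $1\pm\epsilon/10$ by
Theorem~\ref{thm:groth}. Then (\ref{eqn:thin}) and (\ref{eqn:sandwich}) give
$\#\Hecke(w,N)$ within a factor $1\pm\epsilon$. Only parameters $1+\beta\leq2$ occur,
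so all of this takes polynomial time. Repetition and a time limit, as above, make the
total failure probability at most $\frac14$.

For sampling we use self-reducibility, as in
M.~Jerrum-L.~Valiant-V.~Vazirani \cite{JVV}. Sorting words by their last letter gives,
for $w\neq id$ and $N\geq1$,
\[\#\Hecke(w,N)=\sum_{i:\,w(i)>w(i+1)}\big(\#\Hecke(ws_i,N-1)+\#\Hecke(w,N-1)\big).\]
It is trivial to tell which summands vanish. Estimate the others with relative error
$\epsilon/(8N)$ and failure probability $\epsilon/(8nN)$ each. Choose a summand with
probability proportional to its estimate, record the letter $i$, and recurse. Each of
the $N$ choices is within total variation distance $\epsilon/N$ of the exact
one.\qed

\subsection{Remarks}
The exponents in our running times are large, and we have not tried to improve them.
Theorem~\ref{thm:groth} is polynomial in $q$ rather than in $\log q$, so it does not
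reach the top-degree part of $\GG_w^\beta$.

The proof of Theorem~\ref{thm:two}(II) makes no use of the particular order of the
steps. The structure special to Grothendieck polynomials enters through part (I):
by Claim~\ref{claim:span}, the flags can be read off from the vectors. The
Edelman-Greene coefficients $a_{w,\lambda}$ discussed in \cite{MPY} can also be
computed by divided differences and Pieri multiplications. However, we have no
analogue of part (I) for them, and we leave the following open.

\begin{problem}
Is there an FPRAS for $a_{w,\lambda}$, and hence for Littlewood-Richardson
coefficients with unary input?
\end{problem}

\end{document}
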